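\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}
\usepackage{cite}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\n}{\mathbf n}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Strict binding, compactness and existence in every degree
for the planar Skyrme model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the least energy \(E_k\) of maps \(u:\R^2\to\Sp^2\) of
degree \(k\) for
\begin{equation*}
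 E(u)=\int_{\R^2}\bigl(|\nabla u|^2
 +\kappa|\partial_1u\times\partial_2u|^2+V(u_3)\bigr),
\end{equation*}
where \(\kappa>0\) and the potential has a nondegenerate vacuum at the
north pole.  We prove that \(E_k\) is attained for every \(k\) and
every \(\kappa\).  Minimizing sequences are compact modulo
translations, and \(E_{k+l}<E_k+E_l\) whenever \(k,l\ne0\).
The result covers the baby Skyrme model of Piette, Schroers and
Zakrzewski.  No regularity of minimizers is assumed.
By the Poincar\'e inequality and a recurrence for local averages,
a minimizer with zero far field is constant outside a disc.
A unique continuation theorem for planar equations with integrable
coefficients excludes this case.  The far fields of any two minimizers
then give an attractive interaction.
\end{abstract}

\noindent\textbf{Keywords.} Baby Skyrme model; profile decomposition;
strict binding; concentration compactness; unique continuation.

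\medskip
\noindent\textbf{2020 Mathematics Subject Classification.} 58E15, 35J50,
35B60, 49J45.

\section{Introduction}

Let \(\n=(0,0,1)\).  For \(u=(u_1,u_2,u_3):\R^2\to\Sp^2\), set
\(J(u)=u\cdot(\partial_1u\times\partial_2u)\).
Fix \(\kappa>0\) and a potential \(V\in C^\infty([-1,1])\) with
\begin{equation}
 V\geq0,\qquad V(1)=0,\qquad V'(1)<0.
 \label{eq:potential}
\end{equation}
Other zeros of \(V\) are allowed.  Define
\begin{align*}
 X&=\{u:\R^2\to\Sp^2:\ u-\n\in H^1(\R^2),\ J(u)\in L^2(\R^2)\},\\
 E(u)&=\int_{\R^2}\bigl(|\nabla u|^2+\kappa J(u)^2+V(u_3)\bigr)\,dx.
\end{align*}
The degree \(\deg u=(4\pi)^{-1}\int J(u)\) is an integer.  Put
\begin{equation*}
 E_k=\inf\{E(u):u\in X,\ \deg u=k\}.
\end{equation*}
A \emph{minimizer} is a map \(u\in X\) with \(E(u)=E_{\deg u}\).
A dilation of \(\R^2\) replaces \((\kappa,V)\) by
\((\lambda^{-2}\kappa,\lambda^2V)\).  We therefore assume
\(V'(1)=-2\) throughout.  The problem is whether \(E_k\) is attained
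for every \(k\).

The choice \(V(t)=1-t\), up to a factor, is the baby Skyrme model of
Piette, Schroers and Zakrzewski \cite{PSZ}.
Condition \eqref{eq:potential} also covers the potentials \(1-t^2\)
of \cite{Weidig} and \((1-t)+(1-t)^4\) of \cite{SalmiSutcliffe}.
Numerical computations in these papers and in \cite{Foster} find
bound states of higher degree.

The variational theory starts from the concentration--compactness
method of Lions \cite{Lions}.  For the three-dimensional Skyrme model,
Esteban \cite{Esteban} obtained minimizers of degree \(\pm1\), and
reduced the other degrees to the strict binding inequalities
\begin{equation}
 E_{k+l}<E_k+E_l,\qquad k,l\ne0.
 \label{eq:binding}
\end{equation}
For the Faddeev model, Lin and Yang \cite{LinYangFaddeev} obtained
minimizers for an unspecified infinite set of Hopf invariants.
In the plane, Lin and Yang \cite{LinYang} and Li and Zhu \cite{LiZhu}
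treat the degree \(\pm1\) for the potential \((1-t)^2\), with
restrictions on the coupling.  For chiral magnets, minimizers of
higher degree on bounded domains are found in \cite{MSS25}.
To our knowledge, attainment of \(E_k\) under \eqref{eq:potential}
has been open for every \(|k|\geq2\).

The expected source of \eqref{eq:binding} is the force between distant
solitons.  It is attractive for a suitable relative orientation.
This is computed for planar dipoles in \cite{PSZ}.
Manton, Schroers and Singer \cite{MSS04} prove it for smooth
three-dimensional solitons whose leading multipole orders differ by at
most two.  The argument needs a nonzero asymptotic field.
A minimizer, however, is only known to lie in \(X\).  The energy is
polyconvex with unequal upper and lower growth, and the regularity
theory for such integrals is partial \cite{FuscoHutchinson}.
We prove that the asymptotic field is nonzero without using
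regularity.

The scheme resembles that in the work of Deng and Yang \cite{DengYang}
on a critical Grushin embedding.  There, local \(L^2\) gauges select
profiles with a power bound on the remainder.  Strict binding, tested on
the sequences that lose compactness, leaves one profile.
Their vanishing lemma separates a function into averages and an
oscillating part.  The Poincar\'e inequality controls the oscillating
part, and a recurrence controls the averages.
We use a similar separation at spatial infinity, where it takes the place of
pointwise estimates.  Our recurrence acts on the rate of decay.

\begin{theorem}
\label{thm:main}
Let \(\kappa>0\), and assume \eqref{eq:potential}.  Then \(E_k\) is
attained for every \(k\in\mathbb Z\), and \eqref{eq:binding} holds.

If \(k\ne0\) and \((u^j)\) is a minimizing sequence for \(E_k\), then,
along a subsequence, there are \(y_j\in\R^2\) and a minimizer \(u\) of
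degree \(k\) such that
\begin{equation}
 \|u^j(\cdot+y_j)-u\|_{H^1}
 +\|J(u^j)(\cdot+y_j)-J(u)\|_2\longrightarrow0.
 \label{eq:strong}
\end{equation}
\end{theorem}

To describe the asymptotic field, put
\begin{equation*}
 \psi_u=u_1+iu_2,\qquad h_u=|\nabla u|^2+J(u)^2+|u-\n|^2.
\end{equation*}

\begin{theorem}
\label{thm:far-field}
Let \(u\) be a nonconstant minimizer.  Then
\(\int e^{\tau|x|}h_u<\infty\) for every \(\tau<2\), and
\begin{equation}
 (1-\Delta)\psi_u=N_0+\dv N,\qquad |N_0|+|N|\leq Ch_u.
 \label{eq:source}
\end{equation}
The far field
\begin{equation*}
 \mathcal F_u(\omega)=\int_{\R^2}e^{\omega\cdot x}(N_0-\omega\cdot N)\,dx,
 \qquad\omega\in\Sp^1,
\end{equation*}
is real analytic and does not vanish identically.
\end{theorem}

Let \(d_k(u)\) be the infimum of \(\|u-U\|_{H^1}+\|J(u)-J(U)\|_2\)
over the minimizers \(U\) of degree \(k\).

\begin{corollary}
\label{cor:deficit}
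For \(k\ne0\) and \(\delta>0\),
\begin{equation*}
 \inf\{E(u)-E_k:u\in X,\ \deg u=k,\ d_k(u)\geq\delta\}>0.
\end{equation*}
The infimum of \(E_k/k\) over \(k\geq1\) is not attained.
\end{corollary}

\begin{remark}
The condition \(V'(1)<0\) cannot simply be omitted.
For \(V(t)=(1-t)^4\), the classical Bogomol'nyi estimate gives
\(E_k\geq|k|(8\pi+32\pi\sqrt\kappa/3)\).
Equality for a map requires a stereographic coordinate that is an affine
conformal function of \(x\).  Distant truncated copies of these maps
show that the bound equals \(E_k\).  Thus \eqref{eq:binding} fails, and
no minimizer has \(|k|\geq2\).
\end{remark}

\begin{remark}
We do not settle the three-dimensional problem.  Two steps are planar:
the control of \(u\) on circles in Section 3, and the unique
continuation theorem in Section 4.
\end{remark}

Section 2 splits the energy and the degree among profiles.
Section 3 derives a linear equation and exponential decay for
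minimizers.  Section 4 excludes compact support.
Section 5 contains the recurrence and proves Theorem
\ref{thm:far-field}.  Section 6 proves strict binding and Theorem
\ref{thm:main}.  Subadditivity is proved in the appendix.

\section{Profile decomposition and splitting of the degree}

Constants \(C\) may depend on \(\kappa\), \(V\), and on the minimizers
or energy bounds under consideration.
Smooth maps equal to \(\n\) outside a disc are \(H^1\)-dense among
the maps \(u:\R^2\to\Sp^2\) with \(u-\n\in H^1\)
\cite{SchoenUhlenbeck}.  Hence the degree is an integer and is
continuous in \(H^1\).  Applying the degree formula to the form
\((1-p_3)\,d\mathrm{vol}_{\Sp^2}\) gives
\begin{equation}
 \deg u=\frac1{8\pi}\int|u-\n|^2J(u).
 \label{eq:degree}
\end{equation}
Since \(|J(u)|\leq\frac12|\nabla u|^2\), we also have
\(E_k\geq8\pi|k|\).

\begin{lemma}
\label{lem:coercive}
For \(u\in X\),
\begin{equation*}
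 \int h_u\leq C\bigl(E(u)+E(u)^2\bigr),\qquad
 |u-\n|^2\leq C\bigl(V(u_3)+|u-\n|^4\bigr).
\end{equation*}
\end{lemma}

\begin{proof}
Choose \(b\in(0,1)\) with \(V(t)\geq1-t\) for \(1-t\leq2b\).
Since \(|u-\n|^2=2(1-u_3)\), the second bound follows.
Put \(g=\min\{(1-u_3-b)_+,b\}\in W^{1,1}(\R^2)\).
Where \(\nabla g\ne0\), we have \(V(u_3)\geq b\).  Therefore
\begin{equation*}
 b^2|\{1-u_3\geq2b\}|\leq\|g\|_2^2\leq C\|\nabla g\|_1^2
 \leq C\left(\int|\nabla u|\,V(u_3)^{1/2}\right)^2\leq CE(u)^2.
\end{equation*}
Outside this set, \(|u-\n|^2\leq2V(u_3)\).
\end{proof}

Decompositions of the following kind go back to
\cite{Esteban,LinYangFaddeev,LinYang}.  We use a gauge and a power
bound for the remainder, as in \cite[Theorem~2.1]{DengYang}.

\begin{proposition}
\label{prop:profiles}
Let \((u^j)\subset X\) have degree \(k\) and bounded energy.
Along a subsequence, there are at most countably many \(U^i\in X\) and
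points \(y_j^i\), with \(|y_j^i-y_j^{i'}|\to\infty\) for \(i\ne i'\),
such that
\begin{equation*}
 u^j(\cdot+y_j^i)-U^i\rightharpoonup0\ \hbox{ in }H^1
 \hbox{ and a.e.},\qquad
 J(u^j)(\cdot+y_j^i)\rightharpoonup J(U^i)\ \hbox{ in }L^2.
\end{equation*}
Moreover,
\begin{equation}
 \sum_iE(U^i)\leq\liminf_jE(u^j),\qquad
 \sum_i\deg U^i=k,\qquad
 \sum_i\|U^i-\n\|_4^4=\lim_j\|u^j-\n\|_4^4.
 \label{eq:splitting}
\end{equation}
\end{proposition}

\begin{proof}
For each \(j\), select distinct unit lattice squares
\(Q_j^1,Q_j^2,\ldots\), each maximizing \(\int_Q|u^j-\n|^2\) among the
squares not yet selected.  Let \(\Omega_j^I\) be the complement of the
first \(I\) squares.  By Lemma \ref{lem:coercive},
\begin{equation}
 \int_Q|u^j-\n|^2\leq C/I\qquad\hbox{for every lattice square }
 Q\subset\Omega_j^I.
 \label{eq:gauge}
\end{equation}
Sum the inequality
\(\int_Q|f|^4\leq C\|f\|_{L^2(Q)}^2\|f\|_{H^1(Q)}^2\) over these
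squares, and use Cauchy--Schwarz.  This gives
\begin{equation}
 \int_{\Omega_j^I}|u^j-\n|^4\leq CI^{-1},\qquad
 \int_{\Omega_j^I}|u^j-\n|^2|J(u^j)|\leq CI^{-1/2}.
 \label{eq:remainder}
\end{equation}

After a diagonal extraction, the displacement between \(Q_j^\alpha\)
and \(Q_j^\beta\) is eventually constant or tends to infinity.
The first alternative is an equivalence relation on the indices.
For each class \(i\), let \(y_j^i\) be the lower left corner of its
first square.  Extract again to obtain the weak \(H^1\) and
almost-everywhere limits \(U^i\).
The fields \(\partial_1u^j\times\partial_2u^j=J(u^j)u^j\) are bounded in
\(L^2\).  Their components are Jacobian determinants, so their translates
converge to \(\partial_1U^i\times\partial_2U^i\) in distributions, and
hence weakly in \(L^2\).
Multiplication by the translates of \(u^j\), which converge boundedly
almost everywhere, gives the limit for \(J\).
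Lower semicontinuity on finitely many disjoint discs gives the
energy inequality.

If \(\alpha\) belongs to the class \(i\), then \(Q_j^\alpha-y_j^i\) is
eventually a fixed square.  On every lattice square that does not arise
in this way, \eqref{eq:gauge} gives \(U^i=\n\).
The integrals of \(|u^j-\n|^2J(u^j)\) and \(|u^j-\n|^4\) over
\(Q_j^\alpha\) converge to the corresponding integrals for \(U^i\).
Sum over \(\alpha\leq I\), and let \(I\to\infty\).
Equations \eqref{eq:degree} and \eqref{eq:remainder} give the two
identities in \eqref{eq:splitting}.
\end{proof}

\section{Confinement, equations and decay}

In Sections 3--5, \(u\) denotes a minimizer.  We write
\begin{equation*}
 \psi=\psi_u,\qquad h=h_u,\qquad \varepsilon(r)=\int_{|x|>r}h.
\end{equation*}

\subsection{Confinement near the vacuum}

Let \(\vartheta(p)=\arccos p_3\) be the distance from \(p\) to \(\n\).
Fix \(0<\delta_0<\pi/6\) such that \(V(\cos\vartheta)\) is increasing
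on \([0,3\delta_0]\), and
\begin{equation*}
 \tfrac12\leq-\tfrac12tV'(t)\leq2\qquad\hbox{for }t\geq\cos\delta_0.
\end{equation*}
The next lemma uses the folding argument for harmonic maps; see
\cite{Jost}.

\begin{lemma}
\label{lem:confinement}
Let \(D\) be a disc or the exterior of a disc, with
\(\int_D|\nabla u|^2<4\pi\).  Let \(0<\delta\leq\delta_0\).
If the trace of \(u\) satisfies \(\vartheta(u)\leq\delta\) on
\(\partial D\), then \(\vartheta(u)\leq\delta\) a.e. in \(D\).
\end{lemma}

\begin{proof}
Let \(\Phi:\Sp^2\to\Sp^2\) preserve the longitude and replace
\(\vartheta\) by \(\min\{\vartheta,\frac12(3\delta-\vartheta)_+\}\).
Then \(\Phi\) is \(1\)-Lipschitz and fixes \(\{\vartheta\leq\delta\}\).
Near each point of \(\{\vartheta>\delta\}\), its Lipschitz constant is
less than one.  It does not increase the potential.

Replace \(u\) by \(\Phi(u)\) in \(D\).  The new map lies in \(X\), and
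none of the three energy densities increases.
Its degree differs from \(\deg u\) by at most
\((4\pi)^{-1}\int_D|\nabla u|^2<1\), so the degrees agree.
Minimality gives \(\nabla u=0\) a.e. in
\(D\cap\{\vartheta(u)>\delta\}\).
Thus \((\vartheta(u)-\delta)_+\) is constant in \(D\) and has zero trace.
\end{proof}

For almost every \(r\geq1\), the one-dimensional Sobolev inequality gives
\begin{equation}
 \sup_{\partial B_r}\vartheta(u)^2\leq C\int_{\partial B_r}h.
 \label{eq:circle}
\end{equation}
The right side tends to zero along a sequence of radii tending to
infinity.  By Lemma \ref{lem:confinement},
\begin{equation}
 \operatorname*{ess\,sup}_{|x|>r}\vartheta(u)\longrightarrow0
 \qquad(r\to\infty).
 \label{eq:uniform}
\end{equation}
Fix \(R_*\geq1\) such that \(\varepsilon(R_*)<4\pi\) and
\(\vartheta(u)\leq\delta_0\) outside \(B_{R_*}\).

\subsection{A linear equation}

Define a symmetric matrix \(G\geq0\) and two currents by
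\begin{equation*}
 \langle G\xi,\xi\rangle=|\xi_1\partial_2u-\xi_2\partial_1u|^2,\qquad
 K_b=u_3\nabla u_b-u_b\nabla u_3,\quad b=1,2.
\end{equation*}
With \(Y=u_3e_b-u_be_3\), the components of \(K_b\) are
\(Y\cdot\partial_iu\).  Hence
\begin{equation}
 |G|\leq|\nabla u|^2,\qquad
 \langle GK_b,K_b\rangle=|Y\times(\partial_1u\times\partial_2u)|^2
 \leq J(u)^2,\qquad |GK_b|\leq h.
 \label{eq:G-bounds}
\end{equation}

\begin{lemma}
\label{lem:equation}
Let \(\phi\in H^1(\R^2)\cap L^\infty\) be real, with
\(\langle G\nabla\phi,\nabla\phi\rangle\in L^1\).  Then
\begin{equation}
 \int\Bigl(\langle(\mathrm{Id}+\kappa G)K_b,\nabla\phi\rangle
 -\tfrac12V'(u_3)u_b\phi\Bigr)=0,\qquad b=1,2.
 \label{eq:euler}
\end{equation}
\end{lemma}

\begin{proof}
Let \(u^t(x)\) be the rotation of \(u(x)\) through the angle
\(t\phi(x)\), with infinitesimal generator \(Y\).
Up to this rotation,
\begin{align*}
 \partial_iu^t&=\partial_iu+tY\partial_i\phi,\\
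 \partial_1u^t\times\partial_2u^t&=\partial_1u\times\partial_2u
 +tY\times(\partial_1\phi\,\partial_2u-\partial_2\phi\,\partial_1u).
\end{align*}
Thus \(u^t\in X\), and \(t\mapsto u^t-\n\) is continuous in \(H^1\).
The degree is constant.
The two gradient terms of \(E(u^t)\) are quadratic polynomials in \(t\).
By the Binet--Cauchy identity, their linear coefficient is
\(2\int\langle(\mathrm{Id}+\kappa G)K_b,\nabla\phi\rangle\).
For \(|t|\leq1\), the \(t\)-derivative of \(V(u_3^t)\) is bounded by
\(C|\phi|(|u_b|+|\phi|)\in L^1\).  At \(t=0\) it equals
\(-V'(u_3)u_b\phi\).
\end{proof}

Since \(V'(1)=-2\), we have
\begin{equation*}
 |K_b-\nabla u_b|+\left|\tfrac12V'(u_3)u_b+u_b\right|\leq Ch.
\end{equation*}
Together with \eqref{eq:G-bounds} and \eqref{eq:euler}, this proves
\eqref{eq:source}.

Let \(D\) be an open set on which \(\vartheta(u)\leq\delta_0\).
On \(D\), put
\begin{equation*}
 z_b=\frac{u_b}{u_3},\qquad A=u_3^2(\mathrm{Id}+\kappa G),\qquad
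 c=-\tfrac12u_3V'(u_3).
\end{equation*}
Then \(K_b=u_3^2\nabla z_b\), and
\begin{equation}
 A\geq\tfrac12\mathrm{Id},\qquad |A|\leq C(1+|\nabla u|^2),\qquad
 \tfrac12\leq c\leq2.
 \label{eq:coefficients}
\end{equation}
Equation \eqref{eq:euler} becomes the scalar equation
\begin{equation}
 \int_D\bigl(\langle A\nabla z_b,\nabla\phi\rangle+cz_b\phi\bigr)=0.
 \label{eq:linear}
\end{equation}
It holds for every \(\phi\in H^1\cap L^\infty\) that vanishes outside
\(D\) and has \(\langle A\nabla\phi,\nabla\phi\rangle\in L^1\).
The pair \(z=(z_1,z_2)\) is a smooth chart on the closed cap
\(\{\vartheta\leq\delta_0\}\).  Hence
\(\langle G\nabla z_b,\nabla z_b\rangle\asymp J(u)^2\), and
\begin{equation*}
 q:=\sum_b\bigl(\langle A\nabla z_b,\nabla z_b\rangle+cz_b^2\bigr)
 \asymp h,\qquad |G\nabla z_b|\leq C|\nabla u||J(u)|\leq Cq.
\end{equation*}

\subsection{Two estimates at infinity}

\begin{lemma}
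\label{lem:decay}
For every \(\tau<2\), one has \(\int e^{\tau|x|}h<\infty\).
\end{lemma}

\begin{proof}
Let \(0<\tau<2\) and \(0<\delta\leq\delta_0\).
By \eqref{eq:uniform}, \(\vartheta(u)\leq\delta\) outside some \(B_R\).
There \(u_3^2\leq(1+C\delta)c\), and
\begin{equation*}
 \Bigl|\sum_bz_bA\nabla z_b\Bigr|
 \leq u_3^2|z||\nabla z|+C\delta q\leq\left(\tfrac12+C\delta\right)q.
\end{equation*}
Choose \(\delta\) with \(\tau(\frac12+C\delta)<1\).
Let \(\eta=\chi\min\{e^{\tau|x|},T\}\), where the Lipschitz cutoff
\(\chi\) vanishes on \(B_R\) and equals one outside \(B_{R+1}\).
Testing \eqref{eq:linear} with \(\eta z_b\) gives
\begin{equation*}
 \int\eta q\leq\left(\tfrac12+C\delta\right)\int|\nabla\eta|q
 \leq\tau\left(\tfrac12+C\delta\right)\int\eta q+C_R.
\end{equation*}
The constant \(C_R\) is independent of \(T\).
Absorb the first term on the right and let \(T\to\infty\).
\end{proof}

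In particular, \(h^{1/2}\), \(\psi\), and \(\nabla\psi\) are integrable.

\begin{lemma}
\label{lem:caccioppoli}
For \(r\geq R_*\) and \(0<s\leq1\),
\begin{equation*}
 \varepsilon(r+2s)\leq Cs^{-3}
 \left(\int_{|x|>r}|\psi|^2+\varepsilon(r)^2\right).
\end{equation*}
\end{lemma}

\begin{proof}
Choose \(r'\in(r,r+s)\) for which \eqref{eq:circle} holds and
\(\int_{\partial B_{r'}}h\leq\varepsilon(r)/s\).
Lemma \ref{lem:confinement} gives \(|z|^2\leq C\varepsilon(r)/s\)
outside \(B_{r+s}\).
Let \(\eta=0\) on \(B_{r+s}\) and \(\eta=1\) outside \(B_{r+2s}\), with
\(|\nabla\eta|\leq1/s\).
Test \eqref{eq:linear} with \(\eta^2z_b\).  By Cauchy--Schwarz and
\eqref{eq:coefficients},
\begin{equation*}
 \int\eta^2q\leq4\int|z|^2\langle A\nabla\eta,\nabla\eta\rangle
 \leq Cs^{-2}\int_{|x|>r+s}|z|^2(1+|\nabla u|^2).
\end{equation*}
Use \(|z|\leq C|\psi|\) in the first term and the bound for
\(|z|^2\) in the second.
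\end{proof}

\section{Unique continuation with integrable coefficients}

The matrix in \eqref{eq:linear} is only known to be locally integrable.
For uniformly elliptic planar equations, unique continuation follows
from a stream function and a positive multiplier; see
\cite{Alessandrini}.
Maps with integrable distortion are treated in
\cite{IwaniecSverak,ManfrediVillamor}, under a Sobolev hypothesis that
our stream function need not satisfy.
We apply the iterated logarithm estimate from that theory to
a monotone approximation of the equation.

\begin{proposition}
\label{prop:ucp}
There is an absolute constant \(r_0>0\) with the following property.
Let \(B\) be a disc of radius at most \(r_0\).  Let \(A\in L^1(B)\) be a
symmetric matrix with \(A\geq\frac12\mathrm{Id}\), and let
\(0\leq c\leq2\) be measurable.  Put
\begin{equation*}
 \mathcal Q(f,g)=\int_B\bigl(\langle A\nabla f,\nabla g\rangle+cfg\bigr),
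 \qquad\mathcal Q(f)=\mathcal Q(f,f).
\end{equation*}
Suppose that \(z\in H^1(B)\cap L^\infty\), \(\mathcal Q(z)<\infty\), and
\(\mathcal Q(z,\phi)=0\) for all \(\phi\in H_0^1(B)\cap L^\infty\) with
\(\mathcal Q(\phi)<\infty\).
If \(z=0\) on a disc \(B_0\Subset B\), then \(z=0\) in \(B\).
\end{proposition}

\begin{proof}
Let \(A_n\) be obtained by truncating the eigenvalues of \(A\) at
\(n\geq1\), and let \(\mathcal Q_n\) be the corresponding form.
Let \(z_n\) minimize \(\mathcal Q_n\) on \(z+H_0^1(B)\).
Then \(|z_n|\leq\|z\|_\infty\) and
\(\mathcal Q_n(z_n)\leq\mathcal Q(z)\).
For any subsequential weak \(H^1\) limit \(z'\), monotonicity of the
forms gives, along that subsequence,
\begin{equation*}
 \mathcal Q(z)+\mathcal Q(z'-z)=\mathcal Q(z')
 =\sup_m\mathcal Q_m(z')\leq\liminf_n\mathcal Q_n(z_n)\leq\mathcal Q(z).
\end{equation*}
Thus \(z'=z\) and \(\mathcal Q_n(z_n)\to\mathcal Q(z)\).  Hence
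\begin{equation}
 \mathcal Q_n(z-z_n)=\mathcal Q_n(z)-\mathcal Q_n(z_n)\longrightarrow0.
 \label{eq:approximation}
\end{equation}
In particular, \(z_n\to z\) in \(H^1(B)\).

Let \(\phi_n\) minimize \(\mathcal Q_n\) on \(1+H_0^1(B)\).
Then \(0\leq\phi_n\leq1\) and \(\mathcal Q_n(\phi_n)\leq2|B|\).
For \(t\geq0\), put \(g_t=(1-\phi_n-t)_+\) and \(m(t)=\int g_t\), so
that \(-m'(t)=|\{g_t>0\}|\) a.e.
Testing with \(g_t\) gives \(\|\nabla g_t\|_2^2\leq4m(t)\).
The Sobolev and H\"older inequalities give
\(m(t)\leq C|m'(t)|\,\|\nabla g_t\|_2\).
Thus \(m^{1/2}\leq C|m'|\leq C|B|\), and \(m\) vanishes for
\(t\geq C|B|\).
The constants are absolute.  Choose \(r_0\) so that \(\phi_n\geq1/2\).

Set
\begin{equation*}
 w_n=z_n/\phi_n,\qquad
 b_n=\phi_nA_n\nabla z_n-z_nA_n\nabla\phi_n=\phi_n^2A_n\nabla w_n.
\end{equation*}
The two equations give \(\dv b_n=0\).
Write \(b_n=(\partial_2v_n,-\partial_1v_n)\), with \(v_n\in H^1(B)\) and
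\(\int_{B_0}v_n=0\).
For \(f_n=(w_n,v_n)\), the Jacobian is
\(\mathcal J_n=\phi_n^2\langle A_n\nabla w_n,\nabla w_n\rangle\).
Consequently,
\begin{equation}
 |Df_n|^2\leq\mathcal K\mathcal J_n,\qquad
 \mathcal K:=8+|A|\in L^1(B),\qquad \int_B\mathcal J_n\leq C.
 \label{eq:distortion}
\end{equation}
On \(B_0\) we have \(z=0\).  By \eqref{eq:approximation} and dominated
convergence,
\begin{equation*}
 \int_{B_0}|b_n|\leq\|A\|_1^{1/2}\mathcal Q_n(z-z_n)^{1/2}
 +\left(\int_{B_0}|A|z_n^2\right)^{1/2}\mathcal Q_n(\phi_n)^{1/2}
 \longrightarrow0.
\end{equation*}
After a subsequence, \(f_n\to0\) a.e. in \(B_0\), and \(z_n\to z\)
a.e. in \(B\).

Let \(\gamma(t)=1/\log(e+1/t)\), so that
\(\gamma^2=(1+et)t\gamma'\).  For \(0<\epsilon<1\) and \(y\in\R^2\), put
\begin{equation*}
 t=|y|^2+\epsilon,\qquad
 \Lambda_\epsilon(y)=\frac12\int_1^t\frac{\gamma(s)}s\,ds,\qquad
 W(y)=\nabla\Lambda_\epsilon(y)=\frac{\gamma(t)}t\,y.
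\end{equation*}
The field \(W\) and its derivative are bounded, and
\(\dv W\geq2|y|^2\gamma'(t)/t\).
Considering \(t\leq1\) and \(t\geq1\) separately gives
\begin{equation*}
 |W|^2\leq2\dv W+1.
\end{equation*}
For \(\eta\in C_c^\infty(B)\), smooth approximation of \(f_n\) in
\(H^1\) gives
\begin{equation*}
 \int\eta^2(\dv W)(f_n)\mathcal J_n
 =-2\int\eta\,\nabla\eta\cdot(\operatorname{adj}Df_n)W(f_n).
\end{equation*}
Put \(P=\int\eta^2|W(f_n)|^2\mathcal J_n\).  By \eqref{eq:distortion},
\begin{equation*}
 P\leq C+4P^{1/2}\left(\int\mathcal K|\nabla\eta|^2\right)^{1/2},\qquad
 \int|\eta||\nabla(\Lambda_\epsilon\circ f_n)|
 \leq P^{1/2}\|\mathcal K\|_1^{1/2}.
\end{equation*}
Both left sides are therefore bounded independently of \(n\) and
\(\epsilon\).  On a disc \(B'\) with \(B_0\subset B'\Subset B\), the
Poincar\'e inequality yields
\begin{equation*}
 \int_{B'}\int_{B'}
 |\Lambda_\epsilon(f_n(x))-\Lambda_\epsilon(f_n(x'))|\,dx\,dx'\leq C.
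\end{equation*}
Let \(\alpha>0\) and \(D_\alpha=B'\cap\{|z|\geq\alpha\}\).
Since \(|f_n|\geq|z_n|\), Fatou's lemma gives
\begin{equation*}
 |D_\alpha||B_0|\int_\epsilon^{\alpha^2+\epsilon}\frac{\gamma(s)}s\,ds
 \leq C.
\end{equation*}
The integral diverges as \(\epsilon\downarrow0\).
Hence \(|D_\alpha|=0\) for all \(\alpha\) and \(B'\).
\end{proof}

\begin{corollary}
\label{cor:no-compact-support}
A minimizer equal to \(\n\) outside a disc is constant.
\end{corollary}

\begin{proof}
Otherwise the essential support of \(u-\n\) is compact and nonempty.
Choose a point \(x^0\) of this support with largest first coordinate.
For almost every \(r\), the trace of \(u\) on \(\partial B_r(x^0)\) lies
in \(H^1\) and equals \(\n\) on a half-circle.  Hence
\begin{equation*}
 \sup_{\partial B_r(x^0)}\vartheta(u)^2
 \leq2\pi r\int_{\partial B_r(x^0)}|\nabla u|^2.
\end{equation*}
Since \(\nabla u\in L^2\), the right side tends to zero along a sequence
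\(r\downarrow0\).
Lemma \ref{lem:confinement} gives \(\vartheta(u)\leq\delta_0\) on a disc
\(B_r(x^0)\) with \(r\leq r_0\).
By \eqref{eq:coefficients} and \eqref{eq:linear}, Proposition
\ref{prop:ucp} applies to \(z_1\) and \(z_2\).
Thus \(u=\n\) near \(x^0\), contrary to the choice of \(x^0\).
\end{proof}

\section{A recurrence for the rate of decay}

\subsection{Local averages}

For \(\zeta\in\mathbb C^2\), write \(\zeta\cdot\zeta=\zeta_1^2+\zeta_2^2\)
and \(\widehat f(\zeta)=\int e^{\zeta\cdot x}f(x)\,dx\).
The transform of the right side of \eqref{eq:source} is
\begin{equation*}
 S_u(\zeta)=\int e^{\zeta\cdot x}(N_0-\zeta\cdot N)\,dx.
\end{equation*}
By Lemma \ref{lem:decay}, it is holomorphic for \(|\re\zeta|<2\).
Its restriction to \(\Sp^1\) is \(\mathcal F_u\), and
\begin{equation}
 S_u(\zeta)=(1-\zeta\cdot\zeta)\widehat\psi(\zeta),
 \qquad\zeta\in i\R^2.
 \label{eq:transform}
\end{equation}
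We call \((\tau,R)\) \emph{admissible} if \(\tau\geq3/2\), \(R\geq R_*\),
and
\begin{equation*}
 \varepsilon(r)\leq e^{-\tau(r-R)}\qquad\hbox{for all }r\geq R.
\end{equation*}
Lemma \ref{lem:decay} shows that \((3/2,R)\) is admissible for large
\(R\).
Fix \(0\leq\rho\in C_c^\infty(B_1)\) with \(\int\rho=1\), and put
\(\rho_\sigma(x)=\sigma^{-2}\rho(x/\sigma)\).
The next lemma uses the Paley--Wiener division argument familiar from
linear theorems of Rellich type \cite{Treves}.

\begin{lemma}
\label{lem:averages}
Suppose that \(\mathcal F_u=0\) and that \((\tau,R)\) is admissible.
For \(0<\sigma\leq1/\tau\),
\begin{equation*}
 |\rho_\sigma*\psi(x)|\leq CR^2\sigma^{-3}e^{-\frac34\tau(|x|-R)},
\end{equation*}
where \(C\) is independent of \(\tau,R,\sigma\).
\end{lemma}

\begin{proof}
For \(0\leq t<\tau\), the layer-cake formula gives
\begin{equation}
 \int e^{t|x|}h\leq e^{tR}\left(\varepsilon(0)+\frac t{\tau-t}\right).
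 \label{eq:moment}
\end{equation}
Thus \(S_u\) is holomorphic in the tube \(|\re\zeta|<\tau\).
In this tube, the curve \(\zeta\cdot\zeta=1\) consists of the points
\((\cos\alpha,\sin\alpha)\) with \(\cosh\im\alpha<\tau\).
The function \(S_u(\cos\alpha,\sin\alpha)\) vanishes for real
\(\alpha\), hence on the whole strip.
The gradient of \(1-\zeta\cdot\zeta\) does not vanish on the curve.
Therefore \(g=S_u/(1-\zeta\cdot\zeta)\) is holomorphic in the tube.
By \eqref{eq:transform}, it extends \(\widehat\psi\).

If \(p\) is a monic quadratic polynomial and \(f\) is holomorphic near
\(\{|t|\leq\varrho\}\subset\mathbb C\), then
\begin{equation*}
 |f(0)|\leq\varrho^{-2}\max_{|t|=\varrho}|p(t)f(t)|.
\end{equation*}
Indeed, replace each factor \(t-t_i\) of \(p\) by
\(\varrho-\overline{t_i}t/\varrho\), which has the same modulus on the
circle, and use the maximum principle.
Apply this to \(f(t)=g(\zeta+te_1)\), with \(\varrho=1/(8R)\leq\tau/8\).
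For \(\xi,\nu\in\R^2\) and \(|\xi|\leq\frac34\tau\),
\eqref{eq:moment} gives
\begin{equation*}
 |g(\xi+i\nu)|\leq CR^2(\tau+|\nu|)e^{\frac34\tau R}.
\end{equation*}
Since \(|\sigma\xi|\leq1\), we also have
\(|\widehat\rho(\sigma\xi+i\sigma\nu)|\leq C(1+\sigma|\nu|)^{-4}\).
We may thus shift the contour in the Fourier inversion formula:
\begin{equation*}
 \rho_\sigma*\psi(x)=\frac1{4\pi^2}\int_{\R^2}
 e^{-(\xi+i\nu)\cdot x}g(\xi+i\nu)\,
 \widehat\rho(\sigma\xi+i\sigma\nu)\,d\nu.
\end{equation*}
Choose \(|\xi|=\frac34\tau\) in the direction of \(x\), and use
\(\int(\tau+|\nu|)(1+\sigma|\nu|)^{-4}\,d\nu\leq C\sigma^{-3}\).
\end{proof}

\subsection{Improvement of the rate}

\begin{lemma}
\label{lem:recurrence}
Suppose that \(\mathcal F_u=0\).  There is \(C_1\geq1\) such that,
whenever \((\tau,R)\) is admissible, so is
\begin{equation}
 \tau'=\frac{11}{10}\tau,\qquad
 R'=R+\frac{3+\log(C_1R^5\tau^9)}\tau.
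 \label{eq:recurrence}
\end{equation}
\end{lemma}

\begin{proof}
Fix \(r\geq R+1/\tau\), and put
\begin{equation*}
 \lambda=e^{-\tau(r-R)}\leq1,\qquad\sigma=\tau^{-1}\lambda^{1/20}.
\end{equation*}
For \(t\geq R\), we have \(t\leq10Re^{\tau(t-R)/10}\).
Lemma \ref{lem:averages} and polar coordinates give
\begin{equation*}
 \int_{|x|>r}|\rho_\sigma*\psi|^2\leq CR^5\sigma^{-6}\lambda^{7/5}
 =CR^5\tau^6\lambda^{11/10}.
\end{equation*}
The Poincar\'e inequality controls the oscillating part:
\begin{equation*}
 \int_{|x|>r}|\psi-\rho_\sigma*\psi|^2
 \leq\sigma^2\varepsilon(r-\sigma)\leq C\lambda^{11/10}.
\end{equation*}
Apply Lemma \ref{lem:caccioppoli} with \(s=1/\tau\).
Since \(\varepsilon(r)^2\leq\lambda^2\),
\begin{equation*}
 \varepsilon(r+2/\tau)\leq C_1R^5\tau^9e^{-\tau'(r-R)}
 \leq e^{-\tau'(r+2/\tau-R')}.
\end{equation*}
Every radius \(t\geq R'\) has the form \(r+2/\tau\) with
\(r\geq R+1/\tau\).
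\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:far-field}]
Decay, \eqref{eq:source}, and analyticity have been proved above.
Suppose that \(\mathcal F_u=0\).
Start from an admissible pair \((3/2,R_0)\), and iterate
\eqref{eq:recurrence}.  Then \(\tau_j=\frac32(11/10)^j\).
Since \(\log R_j\leq R_j\),
\begin{equation*}
 R_{j+1}\leq\left(1+\frac5{\tau_j}\right)R_j
 +\frac{C(1+\log\tau_j)}{\tau_j}.
\end{equation*}
The series \(\sum_j(1+\log\tau_j)/\tau_j\) converges, so
\(R_\infty=\sup_jR_j<\infty\).  For \(r>R_\infty\),
\begin{equation*}
 \varepsilon(r)\leq e^{-\tau_j(r-R_\infty)}\longrightarrow0.
\end{equation*}
Thus \(u=\n\) outside a disc.  By Corollary
\ref{cor:no-compact-support}, \(u\) is constant.
\end{proof}

\section{Strict binding and compactness}

\subsection{Superposition of two minimizers}

Let \(u,v\) be minimizers of degrees \(k,l\), and put
\(v_y=v(\cdot-y)\).  Define
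\begin{equation*}
 \Gamma(y)=\int\bigl(\nabla\overline{\psi_u}\cdot\nabla\psi_{v_y}
 +\overline{\psi_u}\,\psi_{v_y}\bigr)\,dx,\qquad
 H(y)=\int h_uh_{v_y}\,dx.
\end{equation*}
The function \(\Gamma\) is bounded.  Lemma \ref{lem:decay} and Fubini's
theorem give
\begin{equation}
 \int e^{3|y|/2}H(y)\,dy<\infty.
 \label{eq:H}
\end{equation}

\begin{proposition}
\label{prop:superposition}
For almost every sufficiently large \(y\),
\begin{equation*}
 E_{k+l}\leq E_k+E_l-2\re\Gamma(y)+CH(y).
\end{equation*}
\end{proposition}

\begin{proof}
Let \(\mathsf s(p)=(p_1+ip_2)/(1+p_3)\) be the stereographic coordinate,
and put
\begin{equation*}
 \Psi(p,p')=\mathsf s^{-1}\bigl(\mathsf s(p)+\mathsf s(p')\bigr).
\end{equation*}
This map is smooth on \(\Sp^2\times\Sp^2\) except at \((-\n,-\n)\), and
\(\Psi(p,\n)=\Psi(\n,p)=p\).
Choose a smooth map on \(\R^3\times\R^3\) that agrees with it near
\(\Sigma=\{p_3\geq0\hbox{ or }p_3'\geq0\}\subset\Sp^2\times\Sp^2\).
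We keep the name \(\Psi\), and we extend \(V\) smoothly to \(\R\).
By \eqref{eq:uniform}, \((u,v_y)\in\Sigma\) a.e. for large \(y\).
Put \(w=\Psi(u,v_y)\).  In the pointwise formulas below, we write
\(v\) for \(v_y\).

Let \(\mathcal L\) denote the energy density, and set
\begin{equation*}
 M_u=\partial_1u\times\partial_2u,\qquad Z_u=(u-\n,\nabla u,M_u).
\end{equation*}
Then \(|Z_u|^2=h_u\).  The chain rule gives
\(\nabla w=\Psi_p\nabla u+\Psi_{p'}\nabla v\) and
\begin{equation}
 M_w=(\cof\Psi_p)M_u+(\cof\Psi_{p'})M_v
 +\Psi_p\partial_1u\times\Psi_{p'}\partial_2v
 +\Psi_{p'}\partial_1v\times\Psi_p\partial_2u.
 \label{eq:minors}
\end{equation}
Hence \(\mathcal L(w)=\mathcal G(Z_u,Z_v)\), where \(\mathcal G\) is a
polynomial of degree at most two in \((\nabla u,M_u)\), and of degree at
most two in \((\nabla v,M_v)\).  Its coefficients are smooth functions of
\((u,v)\).  Also \(\mathcal G(Z_u,0)=\mathcal L(u)\) and
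\(\mathcal G(0,Z_v)=\mathcal L(v)\).

For a complex function \(\phi\), put
\(L\phi=((\phi,0),(\nabla\phi,0),0)\), identifying \(\mathbb C\) with
\(\R^2\).
Since \(1-u_3=\frac12|u-\n|^2\) and \(\nabla u_3=-(u-\n)\cdot\nabla u\),
\begin{equation*}
 |Z_u-L\psi_u|\leq Ch_u.
\end{equation*}
Let \(g(Z)\) be a polynomial of degree at most two in the last two
entries of \(Z\).  Suppose that its coefficients have \(C^2\) norm at
most \(\Lambda\) for \(|Z_1|\leq2\), where \(Z_1\) is the first entry.
Taylor's formula for each monomial gives
\begin{equation*}
 |g(Z_u)-g(0)-Dg(0)L\psi_u|\leq C\Lambda h_u.
\end{equation*}
Apply this to \(\mathcal G\) in its second variable.  The remainder is a
function of the same type in the first variable, with
\(\Lambda\leq Ch_v\).  Apply the estimate again to this remainder.

To identify the terms, let \(n_t^\phi=(t\phi,\sqrt{1-t^2|\phi|^2})\) for
smooth \(\phi\).  The vector \(Z\) associated with \(n_t^\phi\) is
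\(tL\phi+O(t^2)\).  Therefore
\begin{equation*}
 \ell_u[\phi]:=D_2\mathcal G(Z_u,0)L\phi
 =\partial_t\mathcal L\bigl(\Psi(u,n_t^\phi)\bigr)\big|_{t=0}.
\end{equation*}
Define \(\ell_v[\phi]=D_1\mathcal G(0,Z_v)L\phi\) in the same way.
Since \(V'(1)=-2\),
\begin{equation*}
 \mathcal L\bigl(\Psi(n_s^\chi,n_t^\phi)\bigr)
 =|s\nabla\chi+t\nabla\phi|^2+|s\chi+t\phi|^2+O(|s|^3+|t|^3).
\end{equation*}
This determines the terms of the expansion at \((0,0)\).  We obtain the
pointwise formula
\begin{equation}
 \mathcal L(w)=\mathcal L(u)+\mathcal L(v)+\ell_u[\psi_v]+\ell_v[\psi_u]
 -2\re\bigl(\nabla\overline{\psi_u}\cdot\nabla\psi_v
 +\overline{\psi_u}\psi_v\bigr)+O(h_uh_v).
 \label{eq:expansion}
\end{equation}

Write \(\ell_u[\phi]=\alpha\cdot\phi+\beta\cdot\nabla\phi\).
The coefficients vanish when \(Z_u=0\), so
\(|\alpha|+|\beta|\leq C(h_u^{1/2}+h_u)\in L^1\).
For \(\phi\in C_c^\infty\) and small \(t\), the maps
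\(\Psi(u,n_t^\phi)\) lie in \(X\) and have degree \(k\).
Minimality gives \(\int\ell_u[\phi]=0\), that is, \(\alpha=\dv\beta\).
The function \(y\mapsto\int\ell_u[\psi_{v_y}]\,dx\) is a sum of
convolutions of \(L^1\) functions, and its Fourier transform is zero.
It therefore vanishes for almost every \(y\).
The same holds for \(\int\ell_{v_y}[\psi_u]\,dx\).

By \eqref{eq:H}, \(H(y)<\infty\) for almost every \(y\).  For these
\(y\), \eqref{eq:minors} gives \(w\in X\), and integration of
\eqref{eq:expansion} gives
\begin{equation*}
 E(w)=E_k+E_l-2\re\Gamma(y)+O(H(y)).
\end{equation*}
Finally, \eqref{eq:minors} and \(\Psi(p,\n)=\Psi(\n,p)=p\) imply
\begin{equation*}
 \int|J(w)-J(u)-J(v_y)|\leq C\int h_u^{1/2}h_{v_y}^{1/2}
 \longrightarrow0\qquad(|y|\to\infty).
\end{equation*}
Degrees are integers, so \(\deg w=k+l\) for large \(y\).
\end{proof}

\subsection{Binding of minimizers}

\begin{proposition}
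\label{prop:binding}
If \(k,l\ne0\) and \(E_k,E_l\) are attained, then
\(E_{k+l}<E_k+E_l\).
\end{proposition}

\begin{proof}
Let \(u,v\) be the two minimizers, and suppose that
\(E_{k+l}\geq E_k+E_l\).
A target rotation about \(\n\) preserves \(E(v)\), \(\deg v\), and
\(h_v\).  It multiplies \(\psi_v\), and hence \(\Gamma\), by a complex
number of modulus one.
Apply Proposition \ref{prop:superposition} with the factors
\(\pm1,\pm i\).  It gives \(|\Gamma(y)|\leq CH(y)\) for almost every
large \(y\).
By \eqref{eq:H}, \(\widehat\Gamma\) is holomorphic for
\(|\re\zeta|<3/2\).

For \(\zeta\in i\R^2\), the convolution formula gives
\begin{equation*}
 \widehat\Gamma(\zeta)=(1-\zeta\cdot\zeta)\,
 \overline{\widehat{\psi_u}(\bar\zeta)}\,\widehat{\psi_v}(-\zeta).
\end{equation*}
Using \eqref{eq:transform}, we obtain
\begin{equation*}
 (1-\zeta\cdot\zeta)\widehat\Gamma(\zeta)
 =\overline{S_u(\bar\zeta)}\,S_v(-\zeta).
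\end{equation*}
Both sides are holomorphic for \(|\re\zeta|<3/2\), so the identity holds
in this tube.  At \(\zeta=\omega\in\Sp^1\), it becomes
\begin{equation*}
 \overline{\mathcal F_u(\omega)}\,\mathcal F_v(-\omega)=0.
\end{equation*}
By Theorem \ref{thm:far-field}, each factor has only finitely many
zeros.  This is a contradiction.
\end{proof}

\subsection{Exclusion of dichotomy}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The constant map attains \(E_0=0\).
Let \(k\ne0\), and apply Proposition \ref{prop:profiles} to a minimizing
sequence.  Put \(k_i=\deg U^i\).
Only finitely many \(k_i\) are nonzero, since \(E(U^i)\geq8\pi|k_i|\).
Equation \eqref{eq:splitting} and Lemma \ref{lem:subadditivity} give
\begin{equation*}
 E_k\geq\sum_iE(U^i)\geq\sum_iE_{k_i}\geq E_k.
\end{equation*}
Thus every profile is a minimizer, and the profiles of degree zero are
constant.  If two degrees, say \(k_1\) and \(k_2\), were nonzero,
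Proposition \ref{prop:binding} would give
\begin{equation*}
 E_k\leq E_{k_1+k_2}+\sum_{i\geq3}E_{k_i}<\sum_iE_{k_i}=E_k.
\end{equation*}
Hence exactly one profile \(u\) is nonconstant.  It has degree \(k\) and
energy \(E_k\).
Every \(E_k\) is now attained, so Proposition \ref{prop:binding} gives
\eqref{eq:binding}.

Translate the sequence to the frame of \(u\).
Each of the three terms of the energy is lower semicontinuous, and their
sum converges.  Hence each term converges.  It follows that
\begin{equation*}
 \nabla u^j\to\nabla u,\quad J(u^j)\to J(u)\ \hbox{ in }L^2,\qquad
 V(u^j_3)\to V(u_3)\ \hbox{ in }L^1.
\end{equation*}
The last identity in \eqref{eq:splitting} gives
\(|u^j-\n|^4\to|u-\n|^4\) in \(L^1\).
By the pointwise bound in Lemma \ref{lem:coercive}, the generalized
dominated convergence theorem gives \(u^j-u\to0\) in \(L^2\).
This proves \eqref{eq:strong}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:deficit}]
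If the first infimum were zero, there would be a minimizing sequence
with \(d_k(u^j)\geq\delta\).
Translates of minimizers are minimizers, so this contradicts
\eqref{eq:strong}.
The second assertion follows from \(E_{2k}/(2k)<E_k/k\).
\end{proof}

\appendix
\section{Cutoffs and subadditivity}

\begin{lemma}
\label{lem:subadditivity}
For all \(k,l\in\mathbb Z\), one has \(E_{k+l}\leq E_k+E_l\).
\end{lemma}

\begin{proof}
Let \(u\in X\) and let \(\delta>0\) be small.
Choose \(r\geq1\) for which \eqref{eq:circle} holds and
\begin{equation*}
 \int_{\partial B_r}h_u+\int_{|x|>r}h_u\leq\delta.
\end{equation*}
Then the trace of \(u\) on \(\partial B_r\) is uniformly close to \(\n\).
Put \(\widetilde u=u\) in \(B_r\), and \(\widetilde u=\n\) outside
\(B_{r+1}\).  For \(r<t<r+1\) and \(\omega\in\Sp^1\), define
\begin{equation*}
 \widetilde\psi(t\omega)=(r+1-t)\psi_u(r\omega),\qquad
 \widetilde u=\Bigl(\widetilde\psi,\sqrt{1-|\widetilde\psi|^2}\Bigr).
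\end{equation*}
The radial derivative is bounded by \(C|\psi_u(r\omega)|\leq C\).
The angular derivative is bounded by \(C|\nabla u(r\omega)|\).
Hence \(h_{\widetilde u}(t\omega)\leq Ch_u(r\omega)\), and
\begin{equation*}
 \widetilde u\in X,\qquad E(\widetilde u)\leq E(u)+C\delta,\qquad
 |\deg\widetilde u-\deg u|\leq C\delta.
\end{equation*}
For small \(\delta\), the degrees agree.
Apply this construction to maps of degrees \(k\) and \(l\), and
translate the results to disjoint discs.  Their energies and degrees
add.  Let \(\delta\downarrow0\) and take infima.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Alessandrini}
G. Alessandrini, Strong unique continuation for general elliptic
equations in 2D, \emph{J. Math. Anal. Appl.} 386 (2012), 669--676.

\bibitem{DengYang}
S. Deng and D. Yang, Profile decomposition, strict binding and global
compactness for a critical Grushin embedding, arXiv:2611.01094 (2026).

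\bibitem{Esteban}
M. J. Esteban, A direct variational approach to Skyrme's model for meson
fields, \emph{Comm. Math. Phys.} 105 (1986), 571--591; erratum, 251
(2004), 209--210.

\bibitem{Foster}
D. Foster, Baby Skyrmion chains, \emph{Nonlinearity} 23 (2010),
465--474.

\bibitem{FuscoHutchinson}
N. Fusco and J. E. Hutchinson, Partial regularity and everywhere
continuity for a model problem from non-linear elasticity,
\emph{J. Austral. Math. Soc. Ser. A} 57 (1994).

\bibitem{IwaniecSverak}
T. Iwaniec and V. \v Sver\'ak, On mappings with integrable dilatation,
\emph{Proc. Amer. Math. Soc.} 118 (1993), 181--188.

\bibitem{Jost}
J. Jost, Existence proofs for harmonic mappings with the help of a
maximum principle, \emph{Math. Z.} 184 (1983), 489--496.

\bibitem{LiZhu}
J. Li and X. Zhu, Existence of 2D Skyrmions, \emph{Math. Z.} 268 (2011),
305--315.

\bibitem{LinYangFaddeev}
F. Lin and Y. Yang, Existence of energy minimizers as stable knotted
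solitons in the Faddeev model, \emph{Comm. Math. Phys.} 249 (2004),
273--303.

\bibitem{LinYang}
F. Lin and Y. Yang, Existence of two-dimensional Skyrmions via the
concentration-compactness method, \emph{Comm. Pure Appl. Math.} 57
(2004), 1332--1351.

\bibitem{Lions}
P.-L. Lions, The concentration-compactness principle in the calculus of
variations. The locally compact case, part 1,
\emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 1 (1984), 109--145.

\bibitem{ManfrediVillamor}
J. J. Manfredi and E. Villamor, An extension of Reshetnyak's theorem,
\emph{Indiana Univ. Math. J.} 47 (1998), 1131--1145.

\bibitem{MSS04}
N. S. Manton, B. J. Schroers and M. A. Singer, The interaction energy of
well-separated Skyrme solitons, \emph{Comm. Math. Phys.} 245 (2004),
123--147.

\bibitem{MSS25}
C. B. Muratov, T. M. Simon and V. V. Slastikov, Existence of higher
degree minimizers in the magnetic skyrmion problem,
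\emph{Arch. Ration. Mech. Anal.} 249 (2025).

\bibitem{PSZ}
B. M. A. G. Piette, B. J. Schroers and W. J. Zakrzewski, Multisolitons
in a two-dimensional Skyrme model, \emph{Z. Phys. C} 65 (1995),
165--174.

\bibitem{SalmiSutcliffe}
P. Salmi and P. Sutcliffe, Aloof baby Skyrmions, \emph{J. Phys. A} 48
(2015), 035401.

\bibitem{SchoenUhlenbeck}
R. Schoen and K. Uhlenbeck, Boundary regularity and the Dirichlet
problem for harmonic maps, \emph{J. Differential Geom.} 18 (1983),
253--268.

\bibitem{Treves}
F. Tr\`eves, Differential polynomials and decay at infinity,
\emph{Bull. Amer. Math. Soc.} 66 (1960), 184--186.

\bibitem{Weidig}
T. Weidig, The baby Skyrme models and their multi-skyrmions,
\emph{Nonlinearity} 12 (1999), 1489--1503.

\end{thebibliography}

\end{document}
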